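\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,mathtools,geometry,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathcal E}
\newcommand{\cB}{\mathcal B}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\bd}{\mathbf d}
\newcommand{\lam}{\lambda}
\newcommand{\Lam}{\Lambda}
\newcommand{\uLam}{\underline\Lambda}
\newcommand{\ulam}{{\underline\lambda}}
\newcommand{\eps}{\epsilon}
\newcommand{\p}{\partial}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\les}{\lesssim}
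\allowdisplaybreaks

\begin{document}
\title[Sharp regularity of the radiation]{The sharp regularity threshold for the radiation of blow-up solutions to energy-critical equivariant wave maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how regular the radiation of a finite-time blow-up solution can be for $k$-equivariant wave maps $\R^{1+2}\to\mathbb S^2$, $k\ge2$. For $k=2$ it never belongs to $H^s\times H^{s-1}$ with $s>1$, and its local energy decays at most logarithmically. For $k\ge3$ it never belongs to $H^{5/4}\times H^{1/4}$, whereas every exponent $s<5/4$ occurs. The nonexistence statements hold for any number of bubbles. They rest on a Riccati inequality for the scale of a bubble, in which the quadratic effect of the radiation has a sign. For $k\ge3$ the cubic effect can dominate, and we use it to produce blow-up.
\end{abstract}
\maketitle

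\section{Introduction}

\subsection{Setting of the problem and main results}
A map $\Psi:\R^{1+2}\to\mathbb S^2$ of the form $\Psi=(\sin u\cos k\vartheta,\sin u\sin k\vartheta,\cos u)$, with $u=u(t,r)$, is a wave map if
\begin{equation}\label{WM}
u_{tt}-\Delta u+\frac{k^2}{r^2}f(u)=0,\qquad f(u)=\tfrac12\sin2u,\qquad \Delta=\p_r^2+\tfrac1r\p_r .
\end{equation}
Throughout, $k\ge2$. For a pair $\vec u=(u,\dot u)$ let
\[
E(\vec u;r_1,r_2)=\pi\int_{r_1}^{r_2}\Big(\dot u^2+u_r^2+k^2\frac{\sin^2u}{r^2}\Big)r\,dr .
\]
The total energy $E(\vec u)=E(\vec u;0,\infty)$ is conserved. The harmonic map $Q(r)=2\arctan(r^k)$ and its rescalings $Q_\lam=Q(\cdot/\lam)$ are static solutions.

The Cauchy problem in the energy class was solved by Shatah and Tahvildar-Zadeh \cite{STZ1,STZ2}. If a solution blows up at a finite time $T_+$, then $\vec u(t)$ converges away from $r=0$ to a finite energy pair $\vec u_0^*$, the \emph{radiation}. What concentrates at the origin is a finite sum of bubbles $\pm Q_{\lam_j(t)}$. This was proved by Jendrej and Lawrie \cite{JL}, after \cite{Struwe,Cote,JiaK,DKMM}. Blow-up solutions for $k\ge2$ were constructed in \cite{RS,RR}, and for $k=2$ with several bubbles in \cite{JK,KP}. For $k=1$ the radiation can be arbitrarily regular \cite{JLR,Jeong}; see also \cite{KST1}.

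Let $(\Psi_0,\Psi_1)$ be the Cauchy data for $\Psi$ that correspond to $\vec u_0^*$. We say that the radiation is \emph{of class $H^s$} if $(\Psi_0,\Psi_1)\in H^s\times H^{s-1}$ in some neighborhood of the origin in $\R^2$. It is always of class $H^1$. Jendrej, Yin and Zhao \cite[Theorem 1.1]{JYZ} proved that for $k\ge2$ the radiation cannot lie in $H^3\times H^2$, and they asked for the sharp threshold. We answer this question.

\begin{thm}\label{thm:main}
Let $k\ge2$ and $s\ge1$. A finite energy solution of \eqref{WM} that blows up in finite time with radiation of class $H^s$ exists if and only if
\[
k=2\ \text{ and }\ s=1,\qquad\text{or}\qquad k\ge3\ \text{ and }\ s<\tfrac54 .
\]
\end{thm}

Blow-up solutions exist for $k=2$ by \cite{RR}. In view of \eqref{morrey} below, Theorem \ref{thm:main} is therefore a consequence of the following statement.

\begin{thm}\label{thm:precise}
\begin{enumerate}
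\item[(i)] If $k=2$, the radiation of every finite energy solution that blows up in finite time satisfies
\[
\limsup_{r\to0}\,|\log r|\,E(\vec u_0^*;0,r)>0 .
\]
\item[(ii)] If $k\ge3$, the radiation of such a solution is never of class $H^{5/4}$.
\item[(iii)] If $k\ge3$, there is a finite energy solution that blows up at a finite time $T_+$ with one bubble, at the scale $\lam(t)\simeq e^{-1/(T_+-t)}$, and whose radiation is of class $H^s$ for every $s<5/4$.
\end{enumerate}
\end{thm}

\begin{rem}
Parts (i) and (ii) place no restriction on the energy or on the number and signs of the bubbles. The regularity hypothesis is only local.
\end{rem}

\begin{rem}
We expect the power of the logarithm in (i) to be optimal, but we do not prove this. The one-bubble solutions of \cite[Section 3]{JK}, modelled on \cite{KST2}, blow up at $t=0$ and contain a term that behaves like $(1-r/t)^{1/2}/(|\log t|+|\log(1-r/t)|)$ near the light cone. Its energy in the cone is of order $|\log t|^{-1}$. In those papers the bound $|\log t|^{-1}$ is printed for the $L^2$ norm of the gradient of the remainder. Taken literally, this agrees neither with that term nor with our proof of (i), and we read it as a bound for the square of the norm. We make no use of it.
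\end{rem}

\subsection{Strategy of the proof}
We reverse time, so that the singularity is at $t=0$. Suppose first that $u=Q_\lam+w$. In \cite{JYZ}, following \cite{J2}, the speed $\lam'$ is bounded through the energy. We estimate the acceleration instead. Up to total derivatives, and terms from $r\simeq t$, the outcome is
\begin{equation}\label{heur}
\frac{\lam''}{\lam}\le-c\int_\lam^t\Big(\frac\lam r\Big)^{2k-4}\frac{w^2}{r^3}\,dr-c'\lam^{k-2}\int_\lam^t\frac{w^3}{r^{k+1}}\,dr .
\end{equation}
A positive concave function cannot be $o(t)$, so blow-up has to overcome the quadratic term. For $k=2$ the cubic term is always the smaller one. Only the region $r\simeq t$ can then drive the collapse, and this gives (i). For $k\ge3$ the right side of \eqref{heur} is at most $C\sup_rw^4/r^2$. For a free wave this quantity is integrable in time at the regularity $H^{5/4}$, which leads to (ii). With several bubbles we apply the inequality to the outermost block of bubbles of equal sign. The bubbles inside that block push it in the favorable direction.

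For (iii) we send in a train of wave packets. Each is tuned so that its cubic effect beats its quadratic effect, and each gives the bubble a small kick.

Several tools are borrowed. The factorization of the linearized operator, and Morawetz estimates for its repulsive conjugate, were brought to this problem by Rodnianski and Sterbenz \cite{RS}; see also \cite{RR}. Lemma \ref{lem:energy} adapts the localized virial correction of \cite{JL} and the weighted sum over bubbles of \cite{DKM,JL2,JYZ}. Lemma \ref{lem:side} is a quantitative form of the exterior energy decay of \cite{CTZ,STZ1}. Constructing a solution from the singular time by compactness goes back to \cite{Merle,Martel}, and prescribing the radiation to \cite{J1,JLR}.

Section \ref{sec:prelim} collects preliminaries. Section \ref{sec:mod} proves the rigorous form of \eqref{heur}, and Section \ref{sec:energy} bounds its error terms by the radiation. Parts (i) and (ii) are proved in Section \ref{sec:proof}, and part (iii) in Section \ref{sec:constr}.

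\subsection{Notation}
We write $g_\lam=g(\cdot/\lam)$, $g_\ulam=\lam^{-1}g_\lam$, $\Lam=r\p_r$ and $\uLam=\Lam+1$. The space $L^2$ and the product $\la\cdot,\cdot\ra$ refer to the measure $r\,dr$, and
\[
\|g\|_H^2=\|g_r\|_{L^2}^2+k^2\|g/r\|_{L^2}^2,\qquad \E=H\times L^2 .
\]
Norms restricted to an interval are denoted by $\E(r_1,r_2)$, and so on. The rescaled radius is $y=r/\lam$. We put $x=\log y$ and $|g|_2^2=\int g^2dx$, so that $\|g\|_H\simeq|g|_2+|g_x|_2\gtrsim\|g\|_\infty$. The cutoff $\chi$ is smooth and nonincreasing, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Finally, $\vec Q=(Q,0)$, $\vec\pi=(\pi,0)$, and $\cM$ is the Hardy--Littlewood maximal operator in time.

\section{Preliminaries}\label{sec:prelim}

\subsection{Cauchy theory and soliton resolution}
We use the following facts from \cite{STZ1,STZ2}; see \cite[Section 2]{JL}. Finite energy data give a unique solution that is continuous in the energy norm, and it depends continuously on the data. It obeys finite speed of propagation and the local energy inequality. It can be continued as long as no energy concentrates at $r=0$. The function $r^{-2/3}(u-u(t,0))$ lies locally in $L^3_tL^6$. The differential identities below are computed for smooth solutions and extend by approximation.

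\begin{thm}[{\cite[Theorem 1]{JL}}]\label{thm:SR}
Let $\vec u$ be a finite energy solution on $(0,t_0]$ that blows up as $t\downarrow0$. After a multiple of $\pi$ is subtracted from $u$, we have $u_0^*(0)=0$ and
\[
\vec u(t)=\sum_{j=1}^N\iota_j(\vec Q_{\mu_j(t)}-\vec\pi)+\vec u_0^*+o_{\E}(1),\qquad \mu_1\ll\dots\ll\mu_N\ll t,
\]
for some $N\ge1$, signs $\iota_j$ and continuous scales $\mu_j$.
\end{thm}

Let $\sigma_j=\iota_j\iota_{j+1}$ and $\mathcal A=\{j<N:\sigma_j=-1\}$. The next lemma is the energy bound in the static modulation lemma of \cite{JL}. It comes from the coercivity and the energy expansion in \cite[Lemmas 2.19 and 2.22]{JL}.

\begin{lem}\label{lem:static}
Suppose $\vec v(t)=\sum_{j=1}^N\iota_j(\vec Q_{\mu_j(t)}-\vec\pi)+\vec h(t)$, where $\|\vec h\|_\E\to0$ and $\mu_j/\mu_{j+1}\to0$. After the scales are multiplied by suitable factors tending to $1$,
\[
\|\vec h\|_\E^2+\sum_{j<N}\Big(\frac{\mu_j}{\mu_{j+1}}\Big)^k\les\sum_{j\in\mathcal A}\Big(\frac{\mu_j}{\mu_{j+1}}\Big)^k+\big(E(\vec v)-NE(\vec Q)\big)_+ .
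\]
\end{lem}

\subsection{Regularity of the radiation}
Near the origin, $\vec u_0^*e^{ik\vartheta}$ is the expression of $(\Psi_0,\Psi_1)$ in normal coordinates at the pole. For $s>1$, smooth maps preserve $H^s_{\rm loc}(\R^2)$, and $H^s\cdot H^{s-1}\subset H^{s-1}$. So the radiation is of class $H^s$ exactly when $\chi(r/r_0)\vec u_0^*e^{ik\vartheta}\in H^s\times H^{s-1}$ for small $r_0$. In that case the Sobolev and H\"older inequalities give, if $1<s<2$,
\begin{equation}\label{morrey}
E(\vec u_0^*;0,r)\les r^{2(s-1)} .
\end{equation}

\subsection{The linearized operator}
Put $S=\sin Q\simeq\min(y^k,y^{-k})$, $\Gamma=\cos Q$ and $\kappa=\|\Lam Q\|_{L^2}^2$. Then $\Lam Q=kS$, $S_x=k\Gamma S$ and $\Gamma_x=-kS^2$. The linearized operator is $L=-\Delta+k^2y^{-2}\cos2Q=A^*A$, where
\[
yAg=-(g_x-k\Gamma g),\qquad yA^*g=g_x+(1+k\Gamma)g,\qquad AA^*=-\Delta+\frac{1+k^2+2k\Gamma}{y^2}.
\]
In particular $A\Lam Q=0$ and $\|A^*g\|_{L^2}\simeq\|g\|_H$. The nonlinear remainder is
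\begin{equation}\label{n}
n(w)=f(Q+w)-f(Q)-f'(Q)w=-2S\Gamma\sin^2w+(1-2S^2)(f(w)-w).
\end{equation}
Let $P$ be the orthogonal projection of $L^2$ onto $(\Lam Q)^\perp$, and let
\[
\cR p=\frac1{yS}\int_0^yS\,Pp\;y'dy'=-\frac1{yS}\int_y^\infty S\,Pp\;y'dy' .
\]
Use the first formula for $y\le1$ and the second for $y\ge1$. Young's inequality in $x$ then shows that every $p\in L^2$ can be written as
\begin{equation}\label{split}
p=-\beta\Lam Q+A^*v,\qquad v=\cR p,\qquad |\beta|+\|v\|_H\les\|p\|_{L^2}.
\end{equation}
The weight $\varpi=\min(y^k,y^{2-2k})$ will be used throughout. It satisfies $S^2\les\varpi$ and $y\varpi^{1/2}\le1$, and
\begin{equation}\label{hardy}
|\varpi^{1/2}y\,\cR G|_2\les|\varpi^{1/2}y^2G|_2 .
\end{equation}
Indeed, $S\varpi^{-1/2}\simeq\min(y^{k/2},y^{-1})$ and $\varpi^{1/2}y^2S$ decay exponentially in $|x|$. Hence $P$ is bounded for the norm on the right, and Young's inequality applies as before.

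Fix a nonzero function $\cZ\ge0$ in $C_c^\infty(\frac12,2)$. Our orthogonality condition is
\begin{equation}\label{orth}
\int\cZ w\,dx=0 .
\end{equation}
Such a function $w$ has a zero in $(\frac12,2)$. Integrating $(w/S)_x=-yAw/S$ from that zero gives
\begin{equation}\label{coer}
\|w\|_{H(0,R)}\les\|Aw\|_{L^2(0,R)}\qquad(R\ge2).
\end{equation}

\subsection{Free waves}
By a free wave we mean a solution of $h_{tt}-\Delta h+k^2r^{-2}h=0$. The norm $\|\vec h\|_\sigma$ of $\vec he^{ik\vartheta}$ in $\dot H^\sigma\times\dot H^{\sigma-1}(\R^2)$ is conserved. The following lemma is proved in Appendix \ref{app}.

\begin{lem}\label{lem:free}
Let $h$ be a free wave.
\begin{enumerate}
\item[(a)] $\|\sup_rr^{-1/2}|h|\,\|_{L^4_t(\R)}\les\|\vec h\|_{5/4}$.
\item[(b)] If $\vec h(0)$ is supported in $[\rho/2,2\rho]$, then for $t\ge0$
\[
r^{-1/2}|h(t,r)|\les\mathsf f\,\Big(\frac\rho{(t+\rho)^2}+\frac{\mathbf 1_{t\le10r}}r\Big),\qquad \mathsf f=\rho\,(\|\vec h\|_1\|\vec h\|_2)^{1/2}.
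\]
At points where $r\ge\rho/2$ or $t\ge10\rho$, the same bound holds with $\mathsf f=(\|\vec h\|_0\|\vec h\|_1)^{1/2}$.
\end{enumerate}
\end{lem}

\section{Estimates on modulation parameters}\label{sec:mod}

\subsection{A multiplier for the linearized flow}
In terms of \eqref{split}, the linearized flow is $w_t=A^*v$, $v_t=-Aw$. We consider bilinear forms
\[
\cB(w,v)=\int(\cK w)\,v\,y\,dx,\qquad \cK w=\omega w+\int K(x,x')w(x')\,dx' .
\]
Their derivative along this flow is $\dot\cB=\cB(A^*v,v)-\cB(w,Aw)$. We call $\cB$ \emph{admissible} if
\[
|\omega|+|\omega_x|\les\varpi,\qquad |K|+|(\p_x+\p_{x'})K|\les\min(\varpi(x),\varpi(x'))\,e^{-2|x-x'|}.
\]
In that case Schur's test and an integration by parts give
\begin{equation}\label{Bbounds}
\begin{gathered}
|\cB(w,v)|\les|\varpi^{1/2}w|_2\,|\varpi^{1/2}yv|_2,\qquad |\cB(w,v)|\les\|v\|_H\int\varpi|w|\,y\,dx,\\
|\cB(w,v)|+|\cB(\Lam w,v)|+|\cB(w,\Lam v)|\les|\varpi^{1/2}w|_2\|v\|_H .
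\end{gathered}
\end{equation}
Set
\[
D=|\varpi^{1/2}w|_2^2+|Sv|_2^2,\qquad \cJ=\la\uLam\Lam Q,A^*v\ra=k^3\int S^3v\,y\,dx .
\]

\begin{lem}\label{lem:mult}
Let $C_0>0$. There are admissible forms $\cB_1$ and $\cB$ such that, for all $w,v\in H$ with \eqref{orth},
\begin{equation}\label{B1}
\cB_1(\Lam Q,v)=0,\qquad \dot\cB_1\le-c|Sw|_2^2+C|Sv|_2^2,
\end{equation}
and, whenever $|\varsigma|\le C_0(|Sv|_2+|Sw|_2)$,
\begin{equation}\label{B}
\dot\cB+\varsigma\big(\cB(\Lam Q,v)+\cJ\big)\le2k^3\int\Gamma S^2w^2dx-cD .
\end{equation}
\end{lem}

\begin{proof}
If $\cK$ is multiplication by $\omega$, then
\begin{equation}\label{local}
\dot\cB=\int\Big[\big(-\tfrac12\omega_x+(1+k\Gamma)\omega\big)v^2-\big(\tfrac12\omega_x+k\Gamma\omega\big)w^2\Big]dx .
\end{equation}
We combine four forms. In this proof $\mathsf o$ stands for $O(|Sv|_2^2+|Sw|_2^2)$.

\emph{The main form.} Let $\cB_0$ correspond to $\omega=-k^2S^2$. Then
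\[
\dot\cB_0=2k^3\int\Gamma S^2w^2dx-k^2|Sv|_2^2,\qquad \cB_0(\Lam Q,v)=-\cJ .
\]

\emph{The region $y\simeq1$.} Let $w^\circ=w-S\int S^3w\,dx/\int S^4dx$ and $\cK_1w=S^{-1}\int_{-\infty}^xS^3w^\circ dx'$. With $M(x)=\int_{-\infty}^xS^4/\int S^4$, the kernel is
\[
K_1=S(x)^{-1}S(x')^3\big(\mathbf 1_{x'<x}-M(x)\big).
\]
Off the diagonal, $K_1$ and its first derivatives are $O(S(x)S(x')e^{-2k|x-x'|})$. So $\cB_1$ is admissible, and $\cK_1\Lam Q=0$. Since $-yAw=S(w^\circ/S)_x$, an integration by parts gives $-\cB_1(w,Aw)=-|Sw^\circ|_2^2$. By \eqref{orth}, $|Sw|_2\les|Sw^\circ|_2$. Next, $A^*v=\p_x(v/y)+(2+k\Gamma)v/y$, and $\cK_1\p_x$ is multiplication by $S^2$ plus an operator whose kernel obeys the bound above. Hence $|\cB_1(A^*v,v)|\les|Sv|_2^2$. This proves \eqref{B1}.

\emph{Large $y$.} Let $\cB_2$ correspond to $\omega=-(1-\chi)y^2S^2$. For $y\ge2$, the coefficient of $v^2$ in \eqref{local} vanishes and that of $w^2$ is $(1+2k\Gamma)y^2S^2\le-c\varpi$. Thus $\dot\cB_2\le-c\int_{y\ge1}\varpi w^2dx+\mathsf o$.

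\emph{Small $y$.} Let $\Phi w=\int_{-\infty}^xe^{-(k+2)(x-x')}w\,dx'$ and $\cK_3w=\chi y^k(w-\frac{k+2}2\Phi w)$. This form is admissible. We have $(\Phi w)_x=w-(k+2)\Phi w$ and $\Phi A^*v=v/y-k\Phi((1-\Gamma)v/y)$, and $1-\Gamma=O(y^{2k})$. Therefore
\[
\dot\cB_3=\int\chi y^k\Big[\frac{k+2}2v^2-\frac{3k}2w^2-\frac{k+2}2\big(v^2-w^2-(k-2)w\Phi w\big)\Big]dx+\mathsf o .
\]
Since $\chi$ is nonincreasing, Young's inequality gives $\int\chi y^kw\Phi w\le\frac2{k+4}\int\chi y^kw^2$. It follows that $\dot\cB_3\le-\frac{3k}{k+4}\int\chi y^kw^2dx+\mathsf o$.

Finally, $|\cB_2(\Lam Q,v)|+|\cB_3(\Lam Q,v)|\les|Sv|_2$. So $\cB=\cB_0+\delta\cB_1+\delta^2(\cB_2+\cB_3)$ satisfies \eqref{B} for small $\delta>0$.
\end{proof}

\subsection{Isolating one bubble}
From here to the end of Section \ref{sec:proof}, $\vec u$ is as in Theorem \ref{thm:SR} and $t$ is small. Constants may depend on $\vec u$, and $o(1)$ refers to $t\to0$.

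The function $u_j=\iota_j(u+\pi\sum_{i\ge j}\iota_i)$ solves \eqref{WM} and is close to $Q_{\mu_j}$ for $r\simeq\mu_j$. The implicit function theorem gives $C^1$ scales $\lam_j=(1+o(1))\mu_j$ such that $u_j(t,\lam_j\cdot)-Q$ satisfies \eqref{orth}. Put $\theta_j=(\lam_j/\lam_{j+1})^k$ for $1\le j<N$, put $\theta_0=\theta_N=0$, and let
\[
\vec h=\chi(r/t)\vec u-\sum_j\iota_j(\vec Q_{\lam_j}-\vec\pi),\qquad \bd^2=\|\vec h\|_\E^2+\sum_j\theta_j,\qquad a=E(\vec u(t);t/4,t/2)^{1/2}.
\]
Then $\bd\to0$. Differentiating the orthogonality conditions gives $|\lam_j'|\les\bd$. The form of $h$ for $r\ge2t$ shows that $(\lam_N/t)^k\les\bd$, and hence $a\les\bd$.

Let $J$ be the least index with $\iota_J=\iota_{J+1}=\dots=\iota_N$. Thus $\sigma_j=1$ for $J\le j<N$, and $\sigma_{J-1}=-1$ if $J>1$. Define
\[
g=u-\sum_{i\ge J}\iota_i(Q_{\lam_i}-\pi),\qquad m(t)=\sup_{\lam_J\le r\le t}\frac{g(t,r)^2}r .
\]

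Choose a $C^1$ function $R(t)\to\infty$ with $|tR'|\le1$ and $R^k\bd\to0$. Fix $j$ and write $\lam=\lam_j$. Let
\[
\nu_-=R\lam_{j-1},\qquad \nu_+=\begin{cases}\lam_{j+1}/R,&j<N,\\ t/4,&j=N,\end{cases}\qquad y_\pm=\nu_\pm/\lam .
\]
For $j=1$ there is no inner cutoff, and all terms with a minus subscript are absent. We have $|\nu_\pm'|\le1$. Set $\chi_j=\chi(r/\nu_+)-\chi(r/\nu_-)$ and
\[
U=\chi_ju_j+\pi(1-\chi(r/\nu_+)),\qquad \dot U=\chi_j\p_tu_j .
\]
Then $U_t=\dot U+F_0$ and $\dot U_t=\Delta U-k^2r^{-2}f(U)+F_1$. The forcing terms are supported in the annuli $[\nu_\pm,2\nu_\pm]$. With $b=u_j$ on the inner annulus and $b=u_j-\pi$ on the outer one,
\[
F_0=b\,\p_t\chi_j,\qquad F_1=b_t\p_t\chi_j-2b_r\p_r\chi_j-b\Delta\chi_j+k^2r^{-2}\big(f(\chi_jb)-\chi_jf(b)\big).
\]
Pass to the variable $y$ and to $\p_\tau=\lam\p_t$, with $w=U-Q$, $p=\lam\dot U$, $G_0=\lam F_0$ and $G_1=\lam^2F_1$. We obtain
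\begin{equation}\label{system}
w_\tau=p+\lam'(\Lam Q+\Lam w)+G_0,\qquad p_\tau=-Lw+\lam'\uLam p-k^2y^{-2}n(w)+G_1 .
\end{equation}
Here $w$ satisfies \eqref{orth}, and $\|p\|_{L^2}\les\bd$. Moreover,
\begin{equation}\label{wh}
w=\chi_j\big(\iota_jh+O(\theta_{j-1}y^{-k}+\theta_jy^k)\big)+O\big(S\,\mathbf 1_{y\notin[2y_-,y_+]}\big),
\end{equation}
and for $j\ge J$ the same holds with $g$ in place of $h$. In particular $\eta:=\|w\|_\infty=o(1)$.

Let $a_\pm$ be the energy norm of $(b,b_t)$ on $[\nu_\pm,2\nu_\pm]$. On these annuli $|yG_0|_2+|y^2G_1|_2\les a_\pm$. The sizes are
\begin{equation}\label{sizes}
\begin{gathered}
a_-\les R^{-k},\quad y_-^k=R^k\theta_{j-1};\qquad a_+\les R^{-k},\quad y_+^{-k}=R^k\theta_j\quad(j<N);\\
a_+\les a,\quad y_+=t/(4\lam)\quad(j=N).
\end{gathered}
\end{equation}
More precisely, up to $o(R^{-k})$ in the energy norm, $(b,b_t)$ equals $(-2\sigma_{j-1}(\lam_{j-1}/r)^k,0)$ on the inner annulus. If $j<N$, it equals $(2\sigma_j(r/\lam_{j+1})^k,0)$ on the outer annulus, up to the same error. On the outer and the inner annulus respectively, $\Lam Q=(2k+o(1))y^{\mp k}$ and
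\[
\int r^{\mp k}\big(2\p_r\chi_j\,\p_rr^{\pm k}+r^{\pm k}\Delta\chi_j\big)r\,dr=-2k .
\]
Consequently
\begin{equation}\label{force}
-\la\Lam Q,G_1\ra=8k^2\big[(\sigma_{j-1}+o(1))\theta_{j-1}-(\sigma_j+o(1))\theta_j\big]+O\big(\mathbf 1_{j=N}\,a\,(\lam/t)^k\big).
\end{equation}

\subsection{The Riccati inequality}
Decompose $p$ as in \eqref{split}, let $D$ be as above, and put
\[
\cG_j=\lam_j^{-2}(D+\theta_{j-1}+\theta_j).
\]

\begin{prop}\label{prop:ric}
For $J\le j\le N$ there are $C^1$ functions $Z_j,I_j,\tilde I_j$ and a positive function $\alpha_j=o(1)$, with $\alpha_N=C(\bd^2+a)$ when $k=2$, such that
\begin{gather}
e^{-I_j}(e^{I_j}Z_j)'\le-(1-\alpha_j)Z_j^2-c\,\cG_j+\frac{\alpha_j}{t^2}+C\mathbf 1_{j>J}\frac{\theta_{j-1}}{\lam_j^2}+C\mathbf 1_{k\ge3}\,m^2,\label{ric}\\
\big|(\log\lam_j-\tilde I_j)'-Z_j\big|\les\alpha_j(|Z_j|+t^{-1})+(\alpha_j\cG_j)^{1/2},\qquad |\lam_j'|/\lam_j\les|Z_j|+\cG_j^{1/2},\label{loglam}\\
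|I_j|+|\tilde I_j|\les\alpha_j^{1/2}\Big(1+\mathbf 1_{k=2}\log\big(1+t(\cG_j/\alpha_j)^{1/2}\big)\Big).\label{Ibound}
\end{gather}
\end{prop}

\begin{proof}
We drop the index $j$.

\emph{Step 1: the corrected velocity.} We have $\uLam A^*v=A^*\Lam v-k^2S^2v/y$, and $\uLam$ is antisymmetric on $L^2$. So \eqref{system} gives
\begin{align}
w_\tau&=A^*v+(\lam'-\beta)\Lam Q+\lam'\Lam w+G_0,\label{weq}\\
v_\tau&=-Aw+\lam'\Lam v-\lam'\cR\big(\beta\uLam\Lam Q+k^2S^2v/y\big)+\cR\big(G_1-k^2y^{-2}n(w)\big),\label{veq}\\
\kappa\beta_\tau&=\lam'\cJ-2k^3\int\Gamma S^2w^2dx+O\Big(\int S|w|^3dx\Big)-\la\Lam Q,G_1\ra .\label{beq}
\end{align}
Testing \eqref{weq} with $\cZ$ yields
\begin{equation}\label{lb}
|\lam'-\beta|\le C_0\big(|Sv|_2+|\lam'|\,|Sw|_2\big).
\end{equation}
Take $\cB$ from Lemma \ref{lem:mult}, and set $\tilde\beta=\beta+\kappa^{-1}\cB(w,v)$ and $Z=\tilde\beta/\lam$. Then $|\tilde\beta-\beta|\les\bd D^{1/2}$ and $|\lam'|\les|\tilde\beta|+D^{1/2}$. This gives the second bound in \eqref{loglam}.

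Differentiate $\cB(w,v)$ by means of \eqref{weq} and \eqref{veq}. The main part is $\dot\cB+(\lam'-\beta)\cB(\Lam Q,v)$. By \eqref{split}, \eqref{hardy} and \eqref{Bbounds}, the other terms are bounded as follows:
\begin{itemize}
\item the terms with a factor $\lam'$ are $O(|\lam'|\,\bd\,D^{1/2})$;
\item the term with $n(w)$ is $O(\eta D)$;
\item the term with $G_1$ is $O\big(D^{1/2}(a_-y_-^{k/2}+a_+y_+^{1-k})\big)$;
\item the term with $G_0$ is $O\big(\bd\,(a_-y_-^k+a_+y_+^{2-2k})\big)$.
\end{itemize}
Add \eqref{beq} and apply \eqref{B} with $\varsigma=\lam'-\beta$. The integrals of $\Gamma S^2w^2$ cancel. With \eqref{sizes} and \eqref{force} we arrive at
\begin{equation}\label{step1}
\kappa\tilde\beta_\tau\le\beta\cJ-c\lam^2\cG+C\Big(\mathbf 1_{j>J}\theta_{j-1}+\bd^2\tilde\beta^2+\mathbf 1_{j=N}\,a\frac{\lam^2}{t^2}+\int S|w|^3dx\Big).
\end{equation}
The choice of $J$ enters here, through the signs in \eqref{force}.

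\emph{Step 2: removing the cross terms.} Let $I=-\kappa^{-1}\la\Lam^2Q,w\ra$ and $\tilde I=\kappa^{-1}\la\Lam Q,w\ra$. Since $\la\Lam^2Q,\Lam Q\ra=-\kappa$, equation \eqref{weq} gives
\[
I_\tau=\lam'-\beta-\cJ/\kappa+O(\mathsf r),\qquad \tilde I_\tau=\lam'-\beta+O(\mathsf r),
\]
where
\[
\mathsf r=|\lam'|\int\big(|(y^2\Lam Q)_x|+|(y^2\Lam^2Q)_x|\big)|w|\,dx+a_-y_-^{k+1}+a_+y_+^{1-k}.
\]
For $k=2$ the weight in this integral is $O(S^2)$, so the first term is $O(\bd D^{1/2})$. For $k\ge3$ the weight is integrable, so the first term is $O(\eta|\lam'|)$. By \eqref{sizes}, the last two terms are $O(\theta_{j-1}+R^{-k/2}\theta_j^{1/2}+\mathbf 1_{j=N}a\lam/t)$. Hence, for a function $\alpha$ as in the statement,
\[
\mathsf r/\lam\les\alpha(|Z|+t^{-1})+(\alpha\cG)^{1/2}.
\]
The first bound in \eqref{loglam} follows. Furthermore,
\begin{align*}
\lam^2e^{-I}(e^IZ)'&=\tilde\beta_\tau+\tilde\beta(I_\tau-\lam')\\
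&=(\tilde\beta_\tau-\beta\cJ/\kappa)-\tilde\beta^2+(\tilde\beta-\beta)(\tilde\beta-\cJ/\kappa)+O(|\tilde\beta|\,\mathsf r).
\end{align*}
Insert \eqref{step1}, use $|\cJ|\les D^{1/2}$, and enlarge $\alpha$ by a constant factor. This proves \eqref{ric}, except for the cubic term.

\emph{Step 3: the cubic term.} We have $S\les\varpi$ for $y\le1$, and for all $y$ if $k=2$. That region contributes $O(\eta D)$, which is absorbed. Let now $k\ge3$ and $y\ge1$. By \eqref{wh}, at each point either $w^2\les\lam ym$ or
\[
|w|\les\theta_{j-1}y^{-k}+\theta_jy^k\mathbf 1_{y\le2y_+}+y^{-k}\mathbf 1_{y\ge y_+}.
\]
Points of the second kind contribute $o(\theta_{j-1}+\theta_j+\lam^2/t^2)$. Fix a small $\delta>0$. At a point of the first kind, $y^{-k}|w|^3\le\delta\varpi w^2$ unless $|w|y^{k-2}>\delta$. The latter forces $y\ge y_*$, where $(\lam m)^{1/2}y_*^{k-3/2}=c\delta$. Such points contribute at most
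\[
C(\lam m)^{3/2}\int_{y_*}^\infty y^{3/2-k}\frac{dy}y\les\delta^{-1}(\lam m)^2 .
\]
This completes the proof of \eqref{ric}.

\emph{Step 4: the size of $I$ and $\tilde I$.} Both are $O(\int y^2S|w|\,dx)$, which is $O(\eta)$ when $k\ge3$. Let $k=2$. Then $y^2S\simeq\min(y^4,1)$, and $D/\lam^2\ge\int\min(y^4,1)r^{-2}w^2dx$. By \eqref{wh} we may assume that $y^2S|w|\les\alpha^{1/2}$ everywhere, and that the region $r\ge t$ contributes $O(\alpha^{1/2})$. For any $B\ge1$, the region $r\le t/B$ contributes $O(t\cG^{1/2}/B)$ by Cauchy--Schwarz. The region $t/B\le r\le t$ contributes $O(\alpha^{1/2}\log B)$. Take $B=1+t(\cG/\alpha)^{1/2}$.
\end{proof}

\section{Energy estimates}\label{sec:energy}

Put $e^*(t)=E(\vec u_0^*;0,3t)$. Apply the local energy inequality from a time $t'\to0$ and use Theorem \ref{thm:SR}. This gives
\begin{equation}\label{flux}
E(\vec u(t);0,t)\le NE(\vec Q)+e^*(t),\qquad E(\vec u(t);t,2t)\le e^*(t).
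\end{equation}

\subsection{The distance to the multi-bubble}
\begin{lem}\label{lem:energy}
For small $t_0$ and $t<t_0$,
\[
\frac{\lam_N(t)^2}{t^2}\les\frac1t\int_0^t\bd^2\les t+t\int_t^{t_0}\frac{e^*(t')}{t'^2}\,dt' .
\]
\end{lem}

\begin{proof}
The first bound follows from $|\lam_N'|\les\bd$. By \eqref{flux}, $E(\chi(r/t)\vec u)\le NE(\vec Q)+Ce^*$. Apply Lemma \ref{lem:static} to this pair. By \eqref{orth}, the scales it provides differ from ours by a relative error bounded by the size of its remainder plus $\sum\theta_j$. Hence
\begin{equation}\label{denergy}
\bd^2\les\sum_{j\in\mathcal A}\theta_j+e^* .
\end{equation}

Fix $j<N$ and a small $\delta>0$. Let $\chi_0(x)\in[0,1]$ be smooth and compactly supported, equal to $1$ for $|x|\le1/\delta$, with $|\chi_0'|\le\delta$. With $\zeta=(1-\chi_0)\Lam Q$ define
\[
V_j=-\lam\la p,\chi_0\Lam U\ra-\lam\la p,\zeta\ra,\qquad\text{so that}\qquad |V_j|\le C_\delta\lam_j\bd .
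\]
For small $t$ we have $U=u_j$ on the support of $\chi_0$, and $w$ has $H$ norm $O(\bd)$ there. By the virial identity, the time derivative of the first term of $V_j$ is
\[
\la\chi_0p,p\ra+\frac12\int\chi_0'\big(y^2p^2+U_x^2-k^2\sin^2U\big)dx+\lam'\la p,\chi_0'\Lam U\ra .
\]
This is at least $k\int\chi_0'S(w_x-k\Gamma w)\,dx-C\delta\bd^2$. By \eqref{system}, the time derivative of the second term is
\[
\la Aw,A\zeta\ra-\la\Lam Q,G_1\ra+k^3\int(1-\chi_0)S\,n(w)\,dx-\lam'\la p+\uLam p,\zeta\ra .
\]
Since $yA\zeta=kS\chi_0'$, the terms linear in $w$ cancel. The last two terms are $O(\delta\bd^2)$ for small $t$, by \eqref{wh}. With \eqref{force},
\[
V_j'\ge8k^2(\sigma_{j-1}\theta_{j-1}-\sigma_j\theta_j)-C\delta\bd^2 .
\]
Let $V=\sum_{j\in\mathcal A}2^{-j}V_j$. Then $V'\ge c\sum_{\mathcal A}\theta_j-C\delta\bd^2$. For small $\delta$, \eqref{denergy} gives $V'\ge c\bd^2-Ce^*$.

Write $\Pi(t)=\int_0^t\bd^2$. We have $|V|=o(\lam_N\bd)=o(1)(t\Pi\Pi')^{1/2}$. Integrating from $0$, we get $\Pi\le Cte^*+\frac12t\Pi'$. That is, $(t^{-2}\Pi)'\ge-2Ct^{-2}e^*$. Integrate this over $[t,t_0]$.
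\end{proof}

\subsection{The self-similar region}
\begin{lem}\label{lem:side}
$\displaystyle\int_0^ta(t')^2\,\frac{dt'}{t'}\les e^*(t)+\bd(t)^2$.
\end{lem}

\begin{proof}
Let $\mathbf e=\frac r2(u_t^2+u_r^2+k^2r^{-2}\sin^2u)$ and $\mathbf m=ru_tu_r$. Then $\mathbf e_t=\mathbf m_r$ and $\mathbf m_t=\mathbf e_r+\mathbf l$, where
\[
\mathbf l=\frac{u_r^2-u_t^2}2+\frac{k^2\sin^2u}{2r^2}-\frac{2k^2f(u)u_r}r,\qquad |\mathbf l|\les\frac{(\mathbf e^2-\mathbf m^2)^{1/2}}r .
\]
With $\rho=r/t$ let $\psi(\rho)=(e^{B\arcsin\rho}-e^{B\arcsin(1/4)})_+$. We compute
\[
\frac d{dt}\int_0^t\big(\psi(1)\mathbf e-\psi(\rho)\mathbf m\big)dr=\int_0^t\Big(\frac{\psi'(\rho)}t(\mathbf e+\rho\,\mathbf m)-\psi(\rho)\mathbf l\Big)dr .
\]
Now $\mathbf e+\rho\,\mathbf m\ge(1-\rho^2)^{1/2}(\mathbf e^2-\mathbf m^2)^{1/2}$ and $(1-\rho^2)^{1/2}\psi'\ge B\psi$. So for large $B$ the right side is at least $ca^2/t$. The integral on the left tends to $\psi(1)NE(\vec Q)/2\pi$ as $t\to0$. We conclude by \eqref{flux} and $E(\vec u(t);t/4,t)\les\bd^2$.
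\end{proof}

\subsection{The maximal function}
\begin{lem}\label{lem:max}
If $k\ge3$ and the radiation is of class $H^{5/4}$, then $\int_T^{2T}t\,m(t)^2dt\to0$ as $T\to0$.
\end{lem}

\begin{proof}
In this proof the indices $i,j$ run from $J$ to $N$, and $S_j=\sin Q_{\lam_j}$. Let $\varphi(t)$ be the distance from $t$ to $\R\setminus[T/2,4T]$, and put
\[
\Sigma=\sum_j(Z_j^2+\cG_j),\qquad \eps=\sup_{t\le4T}\big(\bd+\|(g,u_t)\|_{\E(\lam_J/16,32T)}\big).
\]
Then $\eps\to0$ as $T\to0$. Multiply \eqref{ric} by $\varphi^2e^{I_j}$, sum over $j$ and integrate. Since $I_j=o(1)$ and $\theta_{j-1}\lam_j^{-2}=o(\cG_{j-1})$, we obtain
\begin{equation}\label{Sigma}
\int\varphi^2\Sigma\les T+\int\varphi^2m^2 .
\end{equation}

\emph{Step 1: Duhamel's formula.} Let $\Xi=1-\chi(4r/\lam_J)$. The pair $(\Xi g,\Xi u_t)$ solves the first order free wave system with the source
\begin{equation}\label{source}
\Xi\Big(\sum_j\iota_j\lam_j'\Lam Q_{\underline{\lam_j}},\ -\frac{k^2}{r^2}(\cN_1+\cN_2+\cN_3)\Big)+\big(\Xi_tg,\ \Xi_tu_t-2\Xi_rg_r-g\Delta\Xi\big).
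\end{equation}
Here, with $\mathcal Q=u-g$,
\[
\cN_1=f(\mathcal Q+g)-f(\mathcal Q)-f(g),\qquad \cN_2=f(g)-g,\qquad \cN_3=f(\mathcal Q)-\sum_j\iota_jf(Q_{\lam_j}).
\]
As $t\to0$, this pair tends to $\vec u_0^*$ locally in $\E$. Let $u_L$ be the free wave with data $\chi(r/r_0)\vec u_0^*$. By Lemma \ref{lem:free}(a), $m_L=\sup_ru_L^2/r$ belongs to $L^2_t$.

Cut each term of \eqref{source} into pieces supported in $[\rho/2,2\rho]$, with $\rho$ dyadic. By finite speed of propagation, only $\lam_J/8\le\rho\le16T$ matters for $r\le t\le4T$. Apply Lemma \ref{lem:free}(b) to each piece. For the last pair in \eqref{source} we use the second choice of $\mathsf f$. This is allowed at all points with $r\ge\lam_J(t)$: a piece emitted at time $t'$ has $\rho\le\lam_J(t')$, and $t-t'\le10\rho$ implies $\lam_J(t)\ge\rho/2$.

Let $\mathsf f_\rho(t')$ be the sum of the resulting constants. For $\lam_J(t)\le r\le t$,
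\begin{equation}\label{duh}
\frac{|g(t,r)|}{r^{1/2}}\les m_L(t)^{1/2}+\sum_\rho\int_0^t\mathsf f_\rho(t')\Big(\frac\rho{(t-t'+\rho)^2}+\frac{\mathbf 1_{t-t'\le10r}}r\Big)dt' .
\end{equation}

\emph{Step 2: the sources.} We claim that
\begin{equation}\label{fsum}
\mathsf f_\rho\les\eps\rho^{-1/2},\qquad \Big(\sum_\rho\mathsf f_\rho\Big)^4\les\eps^2(m^2+\Sigma+t^{-2}).
\end{equation}
Let $n_\rho$ and $\eps_\rho$ be the $L^2(dr/r)$ norm and the $H$ norm of $g$ on $[\rho/2,2\rho]$. Then $\sum\eps_\rho^2\les\eps^2$. Also
\begin{equation}\label{Sn}
S_j(\rho)\,n_\rho\les\lam_j(\cG_j+t^{-2})^{1/2}.
\end{equation}
If the annulus lies in $[2\nu_-,\nu_+]$ for the $j$-th bubble, this follows from \eqref{wh} and $S^2\les\varpi$. Otherwise $S_j(\rho)\les\theta_{j-1}^{1/2}+\theta_j^{1/2}+\lam_j/t$, by \eqref{sizes}. We now go through the terms of \eqref{source}.
\begin{itemize}
\item The term with $\lam_j'$ contributes $\rho^{1/2}S_j(\rho)|\lam_j'|/\lam_j$. The sum over $\rho$ is $\les|\lam_j'|\lam_j^{-1/2}\les\eps^{1/2}\Sigma^{1/4}$, by \eqref{loglam}.
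\item We have $|\cN_1|\les\sum S_j|g|$ and $|\Lam\cN_1|\les\sum S_j(|g|+|\Lam g|)$. So $\cN_1$ contributes $\rho^{-1/2}\sum_jS_j(\rho)(n_\rho\eps)^{1/2}$. By \eqref{Sn} the sum over $\rho$ is $\les\eps^{1/2}(\Sigma+t^{-2})^{1/4}$.
\item For $\rho\le2\lam_J$, the term $\cN_2$ obeys the same bounds as $\cN_1$. For larger $\rho$ it contributes $\rho^{-1/2}\eps_\rho\sup_{[\rho/2,2\rho]}g^2\les(m+t^{-1})^{1/2}\eps_\rho^2$.
\item We have $|\cN_3|+|\Lam\cN_3|\les\sum_{i<j}S_iS_j(S_i+S_j)$, and $S_iS_j\les\min(\theta_i,\theta_{j-1})$. The sum over $\rho$ is $\les\sum_j(\theta_{j-1}+\theta_j)\lam_j^{-1/2}\les\eps\Sigma^{1/4}$.
\item The last pair in \eqref{source} has $O(1)$ pieces, all with $\rho\simeq\lam_J$. Their norms satisfy $\|\cdot\|_1\les\eps/\lam_J$ and, after an integration by parts, $\|\cdot\|_0\les n_\rho+|\lam_J'|$. By \eqref{Sn} they contribute $\les\eps^{1/2}(\Sigma+t^{-2})^{1/4}$.
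\end{itemize}
Each individual contribution is also $O(\eps\rho^{-1/2})$. This proves \eqref{fsum}.

\emph{Step 3: conclusion.} Let $T/2<t<4T$ and $\delta=\varphi(t)/2$. For $r\ge\delta/10$ we simply use $r^{-1/2}|g|\les\eps\delta^{-1/2}$. For smaller $r$ we use \eqref{duh}. The times $t'\le t-\delta$ contribute at most $\eps\sum_\rho\rho^{1/2}/(\delta+\rho)\les\eps\delta^{-1/2}$. At the remaining times $\varphi(t')\ge\varphi(t)/2$. With $P_\rho(t)=\rho(|t|+\rho)^{-2}$ and $\tilde{\mathsf f}_\rho=\varphi^{1/2}\mathsf f_\rho$, we get
\[
(\varphi m)^{1/2}\les(Tm_L)^{1/2}+\eps+\sum_\rho P_\rho*\tilde{\mathsf f}_\rho+\cM\Big(\sum_\rho\tilde{\mathsf f}_\rho\Big).
\]
Since $P_\rho*\psi\les\cM\psi$ for $\psi\ge0$, duality gives $\|\sum P_\rho*\tilde{\mathsf f}_\rho\|_{L^4}\les\|\sum\tilde{\mathsf f}_\rho\|_{L^4}$. By \eqref{fsum} and \eqref{Sigma},
\[
\int\varphi^2m^2\les T^2\|m_L\|_{L^2}^2+\eps^2T+\eps^2\int\varphi^2m^2 .
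\]
The left side is finite, because $m\les1/\lam_J$. Hence it is $o(T)$.
\end{proof}

\section{Proof of the main theorem: nonexistence}\label{sec:proof}

\begin{prop}\label{prop:lyap}
For small $t_0$,
\[
\liminf_{t\to0}\Big(\log\frac t{\lam_N(t)}-\int_t^{t_0}\mathfrak e(t')\frac{dt'}{t'}\Big)<\infty,
\]
where $\mathfrak e=C(\bd^2+a)$ if $k=2$, and $\mathfrak e=o(1)+Ct^2m^2$ if $k\ge3$.
\end{prop}

\begin{proof}
We use the index $j=J$ if $k=2$, and all indices $J\le j\le N$ if $k\ge3$. For such $j$ write $z=tZ_j$, $\mathsf g=t^2\cG_j$, $I=I_j$, $\alpha=\alpha_j$, and
\[
Y_j=e^Iz+\log(\lam_j/t)-\tilde I_j,\qquad \cH_j=e^I\big((z-1)^2+\mathsf g\big).
\]
By \eqref{Ibound},
\begin{equation}\label{eI}
|I|\les\alpha^{1/2}+(\alpha\mathsf g)^{1/4},\qquad e^{|I|}+|\tilde I_j|\les(1+\mathsf g)^{1/10}.
\end{equation}
In particular $(1+\mathsf g)^{9/10}\les1+\cH_j$, and therefore $e^I|z|+|\tilde I_j|\les1+\cH_j^{2/3}$.

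Let $\mathsf s_j$ be $t^2e^I$ times the last two terms of \eqref{ric}. From \eqref{ric} and \eqref{loglam},
\begin{align*}
tY_j'\le{}&-e^I(z-1)^2-(z-1)(e^I-1)-ce^I\mathsf g\\
&+\alpha e^I(z^2+1)+C\alpha(|z|+1)+C(\alpha\mathsf g)^{1/2}+\mathsf s_j .
\end{align*}
The second term is at most $\frac12e^I(z-1)^2+\frac12e^II^2e^{2|I|}$. Use \eqref{eI}, separately for $\mathsf g\le1$ and for $\mathsf g\ge1$. This gives
\[
tY_j'\le-c\cH_j+C\alpha_j+\mathsf s_j .
\]
If $k=2$, then $\mathsf s_J=0$. If moreover $J<N$, then $\mathsf g\ge t^2/\lam_{J+1}^2\to\infty$, so $\alpha_J$ is absorbed by $\cH_J$. If $k\ge3$, then $I_j=o(1)$ and $t^2\theta_{j-1}\lam_j^{-2}=o(\cH_{j-1})$. In all cases the sums $Y=\sum Y_j$ and $\cH=\sum\cH_j$ satisfy $tY'\le-c\cH+\mathfrak e$.

Put $\Pi(t)=\int_t^{t_0}\cH\,dt'/t'$. Integrating, and using $\lam_j\le\lam_N\le t$, we find
\[
c\,\Pi(t)+\log\frac t{\lam_N(t)}-\int_t^{t_0}\mathfrak e\,\frac{dt'}{t'}\le C+C\cH(t)^{2/3}.
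\]
Suppose that the proposition fails. Then $1+\Pi\les\cH^{2/3}$ for all small $t$. As a function of $s=|\log t|$, this reads $d\Pi/ds\gtrsim(1+\Pi)^{3/2}$. So $\Pi$ becomes infinite at a finite value of $s$, which is impossible.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:precise}(i)]
Suppose that $e^*(t)=o(1/s)$, where $s=|\log t|$. By Lemma \ref{lem:energy},
\[
\frac1t\int_0^t\bd^2=o(1/s),\qquad \log\frac t{\lam_N}\ge\frac12\log s
\]
for small $t$. Summing over dyadic intervals in $t$ gives $\int_t^{t_0}\bd^2dt'/t'=o(\log s)$. Averaging Lemma \ref{lem:side} over $[t,2t]$ gives $\int_s^\infty a^2ds'=o(1/s)$. By Cauchy--Schwarz, $\int_s^{2s}a\,ds'=o(1)$, and so $\int_t^{t_0}a\,dt'/t'=o(\log s)$. This contradicts Proposition \ref{prop:lyap}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:precise}(ii)]
Suppose that the radiation is of class $H^{5/4}$. By \eqref{morrey} and Lemma \ref{lem:energy}, $\lam_N\les t^{5/4}$. By Lemma \ref{lem:max}, $\int_t^{t_0}\mathfrak e\,dt'/t'=o(|\log t|)$. This again contradicts Proposition \ref{prop:lyap}.
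\end{proof}

\section{Proof of the main theorem: construction}\label{sec:constr}

In this section $k\ge3$.

\subsection{The radiation}
\begin{lem}\label{lem:packet}
There is a real free wave $\phi$, with $\|\vec\phi\|_\sigma<\infty$ for all $\sigma\ge1$, such that
\begin{equation}\label{phi}
|\phi|+|\phi_t|\les\min(r^k,r^{-1/2})\,\mathbf 1_{|t|\le r+1},\qquad -\frac{4k^3}{3\kappa}\iint\frac{\phi^3}{r^{k+1}}\,dr\,dt=1 .
\end{equation}
\end{lem}

\begin{proof}
For real $G\in C_c^\infty(\R)$ consider the free wave
\[
\phi_G=\int_0^\pi G(t+r\cos\vartheta)\cos k\vartheta\,d\vartheta=c\int\hat G(\omega)J_k(\omega r)e^{i\omega t}d\omega .
\]
The second formula shows that its Sobolev norms are finite. If $G$ is supported in $(-1,1)$, the first formula gives the pointwise bound in \eqref{phi}: use Taylor's formula for $r\le1$, and note that $\{\vartheta:|t+r\cos\vartheta|\le1\}$ has measure $O(r^{-1/2})$. After rescaling and multiplying by a constant, it remains to find one $G$ for which the cubic integral is not zero.

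Suppose there is none. By polarization, $\iint\phi_G^2\phi_{G_1}r^{-k-1}dr\,dt=0$ for all $G$ and $G_1$. Choose $G$ with $G^{(k)}(0)\ne0$, and let $G_1=B^kG(\cdot/B)$. Then $\phi_{G_1}$ is $O(r^k)$ uniformly in $B$, and it tends to a nonzero multiple of $r^k$ as $B\to\infty$. By Plancherel's theorem in $t$,
\[
\iint\phi_G^2\,\frac{dr\,dt}r=c\,\|G\|_{L^2(\R)}^2\int_0^\infty J_k(r)^2\frac{dr}r\in(0,\infty).
\]
Dominated convergence gives a contradiction.
\end{proof}

The target scale is $\ell(t)=e^{-1/t}$, for which $\ell'=\ell/t^2$ and $\ell''\simeq\ell/t^4$. Put
\begin{gather*}
t_n=n^{-1/2},\qquad \ell_n=\ell(t_n),\qquad \delta_n=\ell'(t_n)-\ell'(t_{n+1})\simeq n^{1/2}\ell_n,\\
\rho_n=(\delta_n/n^3)^{1/(4k-7)},\qquad \eps_n=n\rho_n^{k-2},\qquad \mu_n=\ell_n/\rho_n .
\end{gather*}
With $\gamma=1/(16k)$, these numbers satisfy
\begin{equation}\label{param}
\begin{gathered}
\eps_n^3\rho_n^{k-1}=\delta_n,\qquad \eps_n^2\rho_n^{2k-3}=\delta_n/n,\qquad \eps_n^4\simeq n^{3/2}\mu_n,\\
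\sum_{i\ge n}\eps_i\rho_i^{k-1}+\Big(\sum_{i\ge n}\eps_i\Big)^3\les\ell_n^{1/2+2\gamma}.
\end{gathered}
\end{equation}
For the last bound, note that $\rho_n^{3k-6}\le\rho_n^{2k-3}$ and $\frac{2k-3}{4k-7}>\frac12+2\gamma$. For large $n_0$ let $T=t_{n_0}$ and
\[
u_L(t,r)=\sum_{n\ge n_0}\eps_n\,\phi\Big(\frac{t-t_n}{\mu_n},\frac r{\mu_n}\Big).
\]
For $1\le s<5/4$ we have
\begin{equation}\label{reg}
\|\vec u_L\|_s\les\sum_n\eps_n\mu_n^{1-s}\les\sum_nn^{3/8}\mu_n^{5/4-s}<\infty .
\end{equation}
From now on $t\le T$, and $o(1)$ denotes a quantity that tends to $0$ uniformly as $n_0\to\infty$.

In the region $r\le2t^4$, the $n$-th packet vanishes unless $t$ lies in the window $W_n=[t_n-3t_n^4,t_n+3t_n^4]$. The windows are disjoint, and $\ell=(1+o(1))\ell_n$ on $W_n$.

\subsection{Uniform estimates}
Let $T_*\in(0,T)$ lie outside the windows, and let $q_0\in[\frac12,2]$. We solve \eqref{WM} forward from $T_*$ and write
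\[
\vec u=\vec Q_{\lam}+\vec u_L+\vec g,\qquad \vec g=(g,\dot g),
\]
where $g(t,\lam\cdot)$ satisfies \eqref{orth}. The data are
\[
\lam(T_*)=q_0\ell(T_*),\qquad \vec g(T_*)=\big(0,-q_0\ell'(T_*)\Lam Q_\ulam\big).
\]
In this section $S$, $A$, $P$ and $n$ are taken at the scale $\lam$. The equations are
\begin{equation}\label{geq}
g_t=\dot g+\lam'\Lam Q_\ulam,\qquad \dot g_t=-A^*Ag+F,\qquad F=-\frac{k^2}{r^2}\big(n(u_L+g)-2S^2u_L\big).
\end{equation}
By \eqref{n}, $r^2|F|\les S^2|u_L|+|u_L|^3+Sg^2+|g|^3$.

Let $q=\lam/\ell$ and $\Theta(t)=\ell(\min(t,T))^{1/2+\gamma}$. Define $\xi$ by
\[
\xi''=\ell''q^{k-1},\qquad (\xi,\xi')(T_*)=q_0(\ell,\ell')(T_*).
\]

\begin{lem}\label{lem:boot}
Suppose that on an interval $[T_*,T^*]\subset[T_*,T]$ we have $\frac14\le q\le4$ and
\begin{equation}\label{boot}
\int_{T_*}^t\frac{\lam'^2}\lam\le t^{-5/2}\ell(t),\qquad \|\vec g(t)\|_{\E(0,R)}\le\Theta(t+R)\quad\text{for all }R\ge2t^4 .
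\end{equation}
Then both bounds in \eqref{boot} hold with an extra factor $o(1)$, and $\lam=\xi+o(\ell)$. Moreover $\|r^{-2}g^3\|_{L^1_tL^2}\les1$, and
\begin{equation}\label{gzero}
\|\vec g(t)\|_\E\les t+\|r^{-2}u_L^3\|_{L^1((0,t);L^2)} .
\end{equation}
\end{lem}

\begin{proof}
Time integrals run from $T_*$ to $t$, and $\Theta$ without an argument means $\Theta(t)$. Note that $\Theta(t+2t^4)\simeq\Theta$, and that $|\lam'|\les\Theta$ by \eqref{orth}. On $r\ge t^4$ we have $S\les(\lam/r)^k$, so the terms carrying a factor $S$ are negligible there.

Let $\tilde g=\chi(r/t^4)g$, and decompose $\chi(r/t^4)\dot g=-\beta\Lam Q_\ulam+A^*v$ as in \eqref{split}. Put
\[
\cL=\int(\tilde g^2+v^2)\,r^{-2}dr .
\]
Then $|S\tilde g|_2^2+|Sv|_2^2\les\lam\cL$, and \eqref{lb} holds with $w=\tilde g$.

\emph{Step 1: the source.} We claim that for $R\ge2t^4$
\begin{equation}\label{Fbound}
\begin{split}
\|F\|_{L^2(0,R)}\les{}&\|r^{-2}u_L^3\|_{L^2(0,R)}+\|r^{-2}S^2u_L\|_{L^2(0,t^4)}\\
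&+\Theta\,(\lam^{-1/2}\cL^{1/2}+\cL)+\Theta(t+R).
\end{split}
\end{equation}
On $(0,t^4)$ we have $\|r^{-2}Sg^2\|_{L^2}\les\Theta\lam^{-1/2}\cL^{1/2}$. We also have $r^{-1/2}g^2\les\Theta\cL^{1/2}$ there, which gives $\|r^{-2}g^3\|_{L^2}\les\Theta\cL$. On $(t^4,R)$, a dyadic decomposition gives
\[
\|r^{-2}g^3\|_{L^2}\les\Theta(t+R)\sum_{2^i\ge t^4}2^{-i}\Theta(t+2^{i+1})^2\les\Theta(t+R).
\]
This proves \eqref{Fbound}.

By \eqref{phi}, the $n$-th packet vanishes for $t+r<t_n-\mu_n$. Its contribution to $\|r^{-2/3}u_L\|_{L^3_tL^6}$ is $O(\eps_n)$. Its contribution to the time integral of the second term of \eqref{Fbound} is $O(\eps_n\rho_n^{k-1})$. Fix $\tau\ge t+2t^4$, and take $R=\tau-t'$ at each time $t'\le t$. By \eqref{param}, the first two terms of \eqref{Fbound} then have time integral $O(\ell(\min(\tau,T))^{1/2+2\gamma})$. Also $\int\Theta\lam^{-1/2}\cL^{1/2}\les\ell^\gamma(\int\cL)^{1/2}$.

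\emph{Step 2: a Morawetz estimate.} Let $\mathsf f=\|F\|_{L^2(0,2t^4)}+(t^{-4}+|\lam'|/\lam)\Theta$. The operators $\lam\p_\lam A,\ \lam\p_\lam A^*:H\to L^2$ and $\lam\p_\lam P:L^2\to L^2$ are bounded. So \eqref{geq} yields
\begin{align*}
\tilde g_t&=A^*v+(\lam'-\beta)\Lam Q_\ulam+O_H(\mathsf f),&(A^*v)_t&=-A^*A\tilde g+O_{L^2}(\mathsf f),\\
v_t&=-A\tilde g+O_H(\mathsf f),&(-A\tilde g)_t&=-AA^*v+O_{L^2}(\mathsf f).
\end{align*}
Let $\mathsf D=\p_r+\frac1{2r}$. For a solution of $h_{tt}=\Delta h-r^{-2}\mathsf q\,h$ one has the identity
\[
\frac d{dt}\la h_t,\mathsf Dh\ra=-\int\big(\mathsf q-\tfrac14-\tfrac12\Lam\mathsf q\big)\frac{h^2}{r^2}\,dr .
\]
For $AA^*$ we have $\mathsf q\ge4$ and $\Lam\mathsf q\le0$. For $A^*A$ we have $\mathsf q=k^2(1-2S^2)$. Hence, up to errors $O(\Theta\mathsf f)$,
\begin{align*}
\tfrac d{dt}\la-A\tilde g,\mathsf Dv\ra&\le-\int v^2r^{-2}dr,\\
\tfrac d{dt}\cB_1(\tilde g,v)&\le-c\lam^{-1}|S\tilde g|_2^2+C\int v^2r^{-2}dr,\\
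\tfrac d{dt}\la A^*v,\mathsf D\tilde g\ra&\le-\int\tilde g^2r^{-2}dr+C\lam^{-1}|S\tilde g|_2^2+C\int v^2r^{-2}dr .
\end{align*}
The second line is \eqref{B1}, with $\cB_1$ taken at the scale $\lam$. In the third line we used \eqref{lb} and $|\la A^*v,\mathsf D\Lam Q_\ulam\ra|\les\lam^{-1}|y^{-1/2}v|_2$.

All three functionals are $O(\Theta^2)$. A linear combination gives $\int\cL\les\Theta^2+\int\Theta\mathsf f$. By \eqref{boot} and Cauchy--Schwarz, $\int\Theta^2|\lam'|/\lam\les t^{-5/4}\Theta^2$. With Step 1,
\[
\int\cL\les t^{-2}\Theta^2+\Theta\ell^\gamma\Big(\int\cL\Big)^{1/2}+\Theta^2\int\cL .
\]
The integral $\int\cL$ is finite, by the same computation and the local $L^3_tL^6$ bound of the Cauchy theory. Therefore
\begin{equation}\label{LE}
\int\cL\les t^{-2}\Theta^2 .
\end{equation}

\emph{Step 3: the energy in a cone.} Fix $\tau$ and let $\mathsf E^2=\int_0^{\tau-t}(\dot g^2+(Ag)^2)r\,dr$. The flux through $r=\tau-t$ has a favorable sign, $A\Lam Q_\ulam=0$, and $\p_\lam A=k^2S^2/(\lam r)$. So
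\[
\mathsf E'\les\|F\|_{L^2(0,\tau-t)}+\Theta\lam^{-1/2}\cL^{1/2}+\Theta .
\]
By \eqref{coer}, Step 1 and \eqref{LE},
\[
\|\vec g(t)\|_{\E(0,\tau-t)}\les\ell(\min(\tau,T))^{1/2+2\gamma}+t^{-1}\ell^\gamma\Theta+t\,\Theta(\tau)=o(\Theta(\tau)).
\]
The same computation with $\tau=\infty$ gives \eqref{gzero}. The bound on $r^{-2}g^3$ follows from Step 1 and \eqref{LE}.

\emph{Step 4: the law for $\lam$.} Let $b=-\kappa^{-1}\la\Lam Q_\ulam,u_t\ra$. From \eqref{WM},
\begin{equation}\label{blaw}
\kappa b'=\frac{\lam'}\lam\big\la(\uLam\Lam Q)_\ulam,u_t\big\ra+\frac{k^3}\lam\int S\,n(u_L+g)\frac{dr}r .
\end{equation}
By \eqref{phi}, \eqref{lb} and $\la\uLam\Lam Q,\Lam Q\ra=0$,
\[
|\lam'-b|+\big|\big\la(\uLam\Lam Q)_\ulam,u_t\big\ra\big|\les X,
\]
where
\[
X=\sum_n\eps_n\rho_n^{k-1}\Big(1+\frac{|t-t_n|}{\mu_n}\Big)^{3/2-k}\mathbf 1_{W_n}+(\lam\cL)^{1/2}+\ell^{3/2}.
\]
From \eqref{param} and \eqref{LE} we get $\int X^2/\lam\les\ell$ and $\int X=o(\ell)$. By \eqref{boot}, the first term of \eqref{blaw} therefore has time integral $O(t^{-5/4}\ell)=o(\ell')$.

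In the second term only $r\le t^4$ matters. By \eqref{n},
\[
S\,n(u_L+g)=-\tfrac23Su_L^3+O\big(S^2g^2+S|g|^3+S^2u_L^2+Su_L^2|g|+S|u_L|^5\big).
\]
The first two errors contribute $O(\int\cL)=o(\ell')$. For the other three we use $S^2\les y^{2-2k}$, $S\les y^{-k}$ and \eqref{phi}. Over $W_n$ they contribute
\[
O\big(\eps_n^2\rho_n^{2k-3}+\Theta(t_n)\eps_n^2\rho_n^{k-1}+\eps_n^5\rho_n^{k-1}\big)=o(\delta_n),
\]
because $\eps_n\gtrsim\ell_n^{1/4}$.

By \eqref{boot} and Cauchy--Schwarz, $\log\lam$ varies by $O(t_n^{1/4})$ on $[t_{n+1},t_{n-1}]$. Also $S=(2+o(1))(\lam/r)^k$ on $W_n$ for each fixed value of $r/\mu_n$. Dominated convergence, \eqref{phi} and \eqref{param} give
\[
-\frac{2k^3}{3\kappa}\int_{W_n}\frac1\lam\int_0^{t^4}Su_L^3\,\frac{dr}r\,dt=\delta_n\big(q(t_n)^{k-1}+o(1)\big)=\int_{t_{n+1}}^{t_n}\ell''q^{k-1}dt+o(\delta_n).
\]
An incomplete window or interval costs $O(\delta_n)=o(\ell'(t_n))$. Summing over $n$, we obtain $b=\xi'+o(\ell')$, and then $\lam=\xi+o(\ell)$.

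Finally $|b|\les\ell'$, so $\int\lam'^2/\lam\les t^{-2}\ell$. This improves the first bound in \eqref{boot}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:precise}(iii)}
Let $x_1=\xi/\ell$ and $x_2=\xi'/\ell'$. By Lemma \ref{lem:boot} and continuity, the solution exists and satisfies \eqref{boot} as long as $t\le T$ and $\frac13<x_1<3$. On that interval
\[
x_1'=\frac{\ell'}\ell(x_2-x_1),\qquad x_2'=\frac{\ell''}{\ell'}\big((x_1+o(1))^{k-1}-x_2\big),\qquad x_1(T_*)=x_2(T_*)=q_0 .
\]
Since $k-1\ge2$, the open sets $\mathcal O_+=\{x_1,x_2>\frac32\}$ and $\mathcal O_-=\{x_1,x_2<\frac23\}$ are forward invariant. The values of $q_0$ whose trajectory enters $\mathcal O_+$, and those whose trajectory enters $\mathcal O_-$, thus form two disjoint relatively open subsets of $[\frac12,2]$. The first contains $2$ and the second contains $\frac12$. Hence some $q_0$ belongs to neither.

For this $q_0$, the function $x_1$ never reaches $2$. Indeed, at the first such time we would have $x_2\ge x_1=2$, which is a point of $\mathcal O_+$. For the same reason $x_1$ never reaches $\frac12$. So the solution exists on $[T_*,T]$ and obeys the conclusions of Lemma \ref{lem:boot} there.

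Let $T_*\to0$. The scales are uniformly Lipschitz and the energies are bounded. Along a subsequence, the scales converge locally uniformly on $(0,T]$, and the solutions converge locally uniformly on $(0,T]\times(0,\infty)$ and weakly in the energy space at each time. The limit $u$ solves \eqref{WM} in the sense of distributions, and it inherits the bounds on $q$ and $\vec g$.

In particular, $u-Q$ solves the free wave equation with a source in $L^1_{\rm loc}((0,T];L^2)$. So $\vec u$ is continuous in the energy norm, and it is the solution given by the Cauchy theory. By \eqref{gzero},
\[
\|\vec u(t)-\vec Q_{\lam(t)}-\vec u_L(t)\|_\E\to0\quad\text{as }t\to0,\qquad \lam(t)\simeq e^{-1/t}.
\]
Thus $\vec u$ blows up at $t=0$ with radiation $\vec\pi+\vec u_L(0)$. By \eqref{reg}, this radiation is of class $H^s$ for all $s<5/4$. Reversing time completes the proof. \qed

\appendix
\section{Estimates for free waves}\label{app}

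We prove Lemma \ref{lem:free}.

(a) By the Hankel transform,
\[
r^{-1/2}h(t,r)=\operatorname{Re}\int_0^\infty\hat G(\omega)\frac{J_k(\omega r)}{(\omega r)^{1/2}}e^{i\omega t}d\omega,\qquad \|G\|_{\dot H^{1/4}(\R)}\simeq\|\vec h\|_{5/4}.
\]
The function $\omega^{-1/2}J_k(\omega)\mathbf 1_{\omega>0}$ lies in $H^1(\R)$. So its inverse Fourier transform $K$ satisfies $(1+|z|)K\in L^2(\R)$. By Cauchy--Schwarz,
\[
\frac{h(t,r)^2}r\les\Big|\int K(z)G(t-rz)\,dz\Big|^2\les\int\frac{|G(t-rz)|^2}{1+z^2}\,dz\les\cM(|G|^2)(t).
\]
Now use the boundedness of $\cM$ on $L^2(\R)$ and the embedding $\dot H^{1/4}(\R)\subset L^4(\R)$.

(b) The support condition gives $\|\vec h\|_0\les\rho\|\vec h\|_1\les\rho^2\|\vec h\|_2$. So the second choice of $\mathsf f$ is bounded by a constant times the first. Apply the inequality $r\psi^2\le2\|\psi\|_{L^2}\|\psi_r\|_{L^2}$ to $\psi=h$ and to $\psi=h/r$. Since $|\p_r(h/r)|\le|\nabla^2(he^{ik\vartheta})|$, we obtain
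\[
r^{-1/2}|h|\les\min\Big(r^{-1}(\|\vec h\|_0\|\vec h\|_1)^{1/2},\ (\|\vec h\|_1\|\vec h\|_2)^{1/2}\Big).
\]
This proves both claims when $t\le10\max(r,\rho)$.

For larger $t$, Poisson's formula reads $h(t,r)=\la\p_tK,h(0)\ra+\la K,h_t(0)\ra$, with
\[
K(t,r,r')=\frac1{2\pi}\int_0^{2\pi}\frac{\cos k\vartheta\,d\vartheta}{(t^2-r^2-r'^2+2rr'\cos\vartheta)^{1/2}} .
\]
Since $\cos k\vartheta$ has mean zero, $|K|+t|\p_tK|+r'|\p_{r'}K|\les rr't^{-3}$ for $r'\le4\rho$. Hence $|h|\les r\rho\,t^{-3}\|\vec h\|_0$, and therefore
\[
r^{-1/2}|h|\les\rho\,t^{-2}(\|\vec h\|_0\|\vec h\|_1)^{1/2}.\qquad\qed
\]

\end{document}
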